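\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,mathrsfs,yhmath}
\usepackage[T1]{fontenc}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\CC}{CC}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ord}{ord}
\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\newtheorem*{lem}{Lemma}
\newtheorem*{prop}{Proposition}
\newtheorem*{thm}{Theorem}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\renewcommand{\L}{\mathcal{L}}
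\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\sN}{\mathscr{N}}
\newcommand{\sU}{\mathscr{U}}
\newcommand{\sW}{\mathscr{W}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\fV}{\mathfrak{V}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\w}[1]{\wideparen{#1}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\be}{\begin{enumerate}[{(}a{)}]}
\newcommand{\ee}{\end{enumerate}}

\begin{document}
\title{Microlocalisation of $\w\D$-modules on rigid analytic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
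We construct a sheaf of microlocal operators on the cotangent bundle of a smooth rigid analytic space of any dimension, and prove that its coherent modules are precisely the co-admissible $\w\D$-modules of Ardakov and Wadsley. We deduce an index formula in terms of characteristic cycles. If the space is proper and its cotangent bundle has an ample formal model, we show that every co-admissible $\w\D$-module is Noetherian and that every weakly holonomic one has finite length. On a projective curve of genus at least two, every weakly holonomic module is moreover a vector bundle with connection outside a finite set.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{Background and motivation}
Much of the classical theory of $\D$-modules takes place on the cotangent bundle. A coherent $\D$-module on a complex manifold $X$ spreads out to a sheaf on $T^\ast X$ \cite{SKK}. The support and multiplicities of this sheaf control the dimension, the length and the Euler characteristic of the module.

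Ardakov and Wadsley \cite{AW} introduced a sheaf $\w\D$ of infinite order differential operators on a smooth rigid analytic space, together with an abelian category of co-admissible $\w\D$-modules. They regard $\w\D$ as a quantisation of $T^\ast X$ and co-admissible modules as its coherent sheaves, and they point out in \cite[\S1.3]{AW} that a microlocal theory is needed to justify this picture. In the absence of such a theory, Ardakov, Bode and Wadsley \cite{ABW} defined the dimension $d(\sM)$ of a co-admissible module homologically. They proved that $d(\sM)\geq\dim X$ when $\sM\neq0$, and called $\sM$ \emph{weakly holonomic} if $d(\sM)\leq\dim X$. They also found weakly holonomic modules with infinite length and with infinite dimensional fibres.

In this paper we construct the microlocal theory. We then use it to show that, on a class of proper spaces containing all curves of genus at least two, weak holonomicity alone forces finite length.

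\subsection{The uncertainty principle}\label{Uncertainty}
One cannot localise on every affinoid subdomain of $T^\ast X$. Suppose that $[\partial,x]=1$ in a non-zero Banach algebra, and that $x/\alpha$ and $\partial/\beta$ are power-bounded for scalars $\alpha,\beta$. The identity $\ad(\partial)^j(x^j)=j!$ then forces $|\alpha\beta|\geq\lim|j!|^{1/j}$. So a subdomain which is narrow in one direction must be wide in the conjugate direction, and the subdomains of acceptable size are not closed under intersection.

A choice must therefore be made. We use a $G$-topology which, near a covector $\xi$, resolves distances of about $|\xi|^{-1/2}$ in the base and $|\xi|^{1/2}$ in the fibre. By the inequality above, the product of these two scales is optimal up to a constant.

\subsection{Main results}\label{MainResults}
Let $K$ be a complete discretely valued field of characteristic zero, with uniformiser $\pi$ and residue field $k$. Let $\sL$ be a Lie algebroid on a reduced, quasi-compact, separated rigid $K$-analytic space $X$, and let $q\colon T\to X$ be the total space of its dual. When $X$ is smooth and $\sL=\T$, we have $T=T^\ast X$ and the completed enveloping algebra $\w{\sU(\sL)}$ of \cite{AW} is $\w\D$. Fix a formal model $\fX$ of $X$ and a locally free Lie lattice $\L$ in $\sL$; these always exist.

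\begin{MainThm}\label{MainSheaf}
The pair $(\fX,\L)$ determines a $G$-topology on $T$, whose objects we call \emph{quantisable}, and a sheaf of $K$-algebras $\sW$ on it with the following properties.
\be
\item Every quantisable set has a finite covering by \emph{basic} ones. A basic set $V$ is affinoid, and $\sW(V)$ is a Noetherian Banach algebra obtained from $\O(V)$ by a convergent star product. The restriction maps between these algebras are flat on both sides.
\item Coherent $\sW$-modules on a basic set $V$ have vanishing higher \v{C}ech cohomology, and are equivalent to finitely generated $\sW(V)$-modules.
\item The tubes $Y_m=\{\|\xi\|\leq|\pi|^{-m}\}$, $m\geq2$, are quantisable. If $V\subset T$ is any quasi-compact admissible open set disjoint from the zero section, then $\pi^{-m}V$ is quantisable for all large $m$.
\ee
\end{MainThm}

\begin{MainThm}\label{MainEquiv}
There is an equivalence of abelian categories
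\[\mu\colon\left\{\begin{array}{c}\text{co-admissible}\\ \w{\sU(\sL)}\text{-modules on }X\end{array}\right\}\stackrel{\cong}{\longrightarrow}\left\{\begin{array}{c}\text{coherent}\\ \sW\text{-modules on }T\end{array}\right\}\]
sending $\w{\sU(\sL)}$ to $\sW$. If $U$ is the generic fibre of an open subset of $\fX$, then $\sM(U)=\varprojlim_m\mu(\sM)(Y_m\cap q^{-1}U)$.
\end{MainThm}

When $X$ is a point, this describes co-admissible modules over the Arens--Michael envelope $\w{U(\mathfrak g)}$ as coherent sheaves on a quantisation of $\mathfrak g^\ast$.

Now suppose that $X$ is smooth of pure dimension $n$ and that $\sL=\T$. Each tube $Y_m$ reduces modulo $\pi$ to the same vector bundle $E$ over $\fX_k$. The support of $\mu(\sM)$ in $Y_m$ reduces to a closed subset $\Ch_m(\sM)$ of $E$. When $\sM$ is weakly holonomic we obtain an effective $n$-cycle $\CC_m(\sM)$. These cycles need not stabilise as $m$ grows, but their intersection number with the zero section does.

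\begin{MainThm}\label{MainIndex}
Let $\sM$ be a non-zero co-admissible $\w\D$-module on $X$.
\be
\item $\dim\Ch_m(\sM)=d(\sM)$ for all large $m$.
\item If $X$ is proper, then $\sM$ has finite dimensional de Rham cohomology. If in addition $\sM$ is weakly holonomic, then for all large $m$ its Euler characteristic is
\[\chi(\sM)=(-1)^n\deg 0^!\CC_m(\sM).\]
\ee
\end{MainThm}

We say that $\Omega^1_X$ \emph{has an ample model} if, after a finite extension of $K$, it extends to a vector bundle on a formal model of $X$ whose restriction to the special fibre is ample. This holds for every projective curve of genus at least two, by the stable reduction theorem. In higher dimensions it holds, by \cite{Xie}, for a complete intersection in $\mathbb P^N$ of codimension at least $N/2$ and large multidegree whose reduction is general.

\begin{MainThm}\label{MainFinite}
Suppose that $X$ is smooth and proper, and that $\Omega^1_X$ has an ample model.
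\be
\item Every co-admissible $\w\D$-module on $X$ satisfies the ascending chain condition on co-admissible submodules.
\item Every weakly holonomic $\w\D$-module $\sM$ on $X$ has finite length, at most $(-1)^n\chi(\sM)$.
\ee
\end{MainThm}

For curves we can say more, and the hypothesis is sharp.

\begin{MainThm}\label{MainCurves}
Let $X$ be a smooth, projective, geometrically connected curve of genus $g$.
\be
\item Suppose that $g\geq2$ and that $\sM$ is weakly holonomic. Then $\sM$ is a vector bundle with connection outside a finite set $S$ of points of $X$. If $r$ is its rank, then $(2g-2)r+|S|\leq-\chi(\sM)$.
\item If $g\leq1$, then there is a weakly holonomic module on $X$ which is not Noetherian.
\ee
\end{MainThm}

The topology in Theorem \ref{MainSheaf} and the sets $\Ch_m(\sM)$ depend on $(\fX,\L)$, and we prove no involutivity theorem for them. We do not know whether the ampleness of $\Omega^1_X$ itself suffices in Theorem \ref{MainFinite}.

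\subsection{Related work}
As far as we know, the idea of quantising sufficiently large subdomains of the rigid cotangent bundle is due to Ardakov and Wadsley; see the survey \cite{Ard}. Following work of Abe \cite{Abe} on arithmetic $\D$-modules, Hallopeau \cite{Hal1,Hal2} constructed microlocalisations and characteristic varieties for co-admissible modules on curves. He proved finite length for his sub-holonomic modules, which are defined by a condition on the characteristic variety. Reichardt \cite{Rei} proved finite length for completions of holonomic $\D$-modules. Theorems \ref{MainFinite} and \ref{MainCurves} need no such additional hypothesis on the module. For projective $X$, the finite dimensionality in Theorem \ref{MainIndex}(b) follows from Bode's work on direct images \cite{Bode}.

Several of our methods have precedents. The Ore localisations of \S\ref{Star} are those used by Kapranov \cite{Kap}. The argument in \S\ref{Criterion} adapts one used by Huyghe, Schmidt and Strauch \cite{HSS} for blow-ups of the base; we apply it to blow-ups of the cotangent bundle. Characteristic varieties at a fixed level appear in \cite{Ber2} and \cite{AW13}. Theorem \ref{MainIndex}(b) is an analogue of the Dubson--Kashiwara index formula, and of Berthelot's arithmetic version \cite{Ber2}. Franecki and Kapranov \cite{FK} combined such a formula with positivity properties of the cotangent bundle.

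\subsection{Structure of the paper}
Section \ref{Gen} collects facts about flat non-commutative deformations of $k$-schemes. In Section \ref{Blow} we show that a quantised formal scheme can be blown up along any ideal that is not too deep, without changing its coherent modules after inverting $\pi$. Section \ref{Micro} applies this to $T$ and proves Theorems \ref{MainSheaf} and \ref{MainEquiv}. In Section \ref{Cycles} we use one such blow-up to compare the cycles at consecutive levels, and prove Theorem \ref{MainIndex}. Theorems \ref{MainFinite} and \ref{MainCurves} are proved in Sections \ref{Ample} and \ref{Curves}.

\subsection{Conventions}
We write $\R$ for the valuation ring of $K$. If $\M$ is an $\R$-module or a sheaf of them, then $\ol\M=\M/\pi\M$ and $\M_K=\M\otimes_\R K$, and $\M[\pi^j]$ is the kernel of $\pi^j$. Formal schemes are separated, flat and locally topologically of finite type over $\R$. Modules are left modules, and ``coherent'' means locally finitely presented. For a closed subset $Z$ of a Noetherian scheme, $G_0(Z)$ is the Grothendieck group of coherent sheaves supported on $Z$.

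\section{Generalities}\label{Gen}
\subsection{Deformations}\label{Deform}
Let $Y$ be a separated $k$-scheme locally of finite type. A \emph{deformation} of $Y$ is a $\pi$-torsion-free sheaf of $\R$-algebras $\W=\varprojlim\W/\pi^j\W$, together with an isomorphism $\ol\W\cong\O_Y$. A \emph{lattice} in a coherent $\W_K$-module $M$ is a coherent $\W$-submodule $\M$ such that $\M_K=M$. The following facts are standard; compare \cite[\S3]{Ber1} and \cite[Chapter 1]{KS}.

\begin{lem}
\be
\item For affine open sets $V'\subset V$, the ring $\W(V)$ is Noetherian and $\pi$-adically complete with reduction $\O(V)$, and $\W(V')$ is flat over it on both sides.
\item If $Y$ is affine, then coherent $\W$-modules have no higher cohomology, and $\Gamma(Y,-)$ is an equivalence onto finitely generated $\W(Y)$-modules.
\item If $Y$ is quasi-compact, then every coherent $\W_K$-module has a lattice. In particular, (b) also holds for $\W_K$.
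\ee
\end{lem}
\begin{proof}
(a) Each $\W/\pi^j\W$ is an iterated extension of copies of $\O_Y$, so it is acyclic on affine open sets. By the Mittag-Leffler argument, $\W$ is also acyclic there, and $\W(V)$ is complete with $\gr\W(V)=\O(V)[t]$. Now apply \cite[Propositions 1.1 and 1.2]{ST}.

(b) Let $N$ be a finitely generated module over $W=\W(Y)$. The augmented \v{C}ech complex of $\W$ for a finite affine covering of an affine open set is a bounded exact complex of flat $W$-modules, so it remains exact after tensoring with $N$. Hence $V\mapsto\W(V)\otimes_WN$ defines an acyclic sheaf $\widetilde N$, and $N\mapsto\widetilde N$ is exact and fully faithful.

A coherent module $\M$ is locally of this form. It is therefore complete, and each $\pi^j\M/\pi^{j+1}\M$ is a coherent $\O_Y$-module. So generators of $\ol\M(Y)$ lift to $\M(Y)$, and the lifts generate $\M$ by Nakayama's Lemma. Applying this again to the sheaf of relations gives a global finite presentation.

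(c) Lattices exist locally. By induction, suppose that $Y=Y_1\cup Y_2$ with $Y_2$ affine, and that $\M_i$ is a lattice on $Y_i$. After rescaling, $\pi^c\M_2\subset\M_1\subset\M_2$ on $Y_{12}=Y_1\cap Y_2$. Put $\Q=\M_2/\M_1$ there. For affine $U,V\subset Y_{12}$, the map $\W(V)\otimes_{\W(Y_2)}\Q(U)\to\Q(U\cap V)$ is bijective, by flatness and d\'evissage to the case $\pi\Q=0$. Using a finite affine covering of $Y_{12}$, we get $\W(V)\otimes_{\W(Y_2)}\Q(Y_{12})=\Q(V)$. So if $N$ is the kernel of $\M_2(Y_2)\to\Q(Y_{12})$, then the lattice $\widetilde N$ agrees with $\M_1$ on $Y_{12}$.
\end{proof}

\subsection{Lemma}\label{Brauer}
Suppose that $Y$ is quasi-compact. If $\Q$ is a coherent $\W$-module which is killed by a power of $\pi$ and supported on $Z$, then $[\ol\Q]=[\Q[\pi]]$ in $G_0(Z)$.
\begin{proof}
The difference is additive in $\Q$ by the Snake Lemma, and it vanishes when $\pi\Q=0$.
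\end{proof}
Let $\M$ be a lattice in $M$. By Nakayama's Lemma, $\ol\M$ and $M$ have the same support $Z$. Applying the Lemma to the quotient of two nested lattices shows that $[\ol\M]\in G_0(Z)$ depends only on $M$.

\subsection{A criterion for equivalence}\label{Criterion}
We call an ideal $\J\subset\W$ \emph{invertible} if locally $\J=\W g$, where $g$ is a unit in $\W_K$, and conjugation by $g$ is an automorphism of $\W$ which is trivial modulo $\pi$. Then $\O(1):=\ol\J$ is a line bundle. For a lattice $\M$ and $l\in\mathbb Z$, the lattice $\J^l\M$, locally equal to $g^l\M$, has reduction $\ol\M(l)$.

\begin{prop}
Let $f\colon(Y',\W')\to(Y,\W)$ be a morphism of deformations with $Y'\to Y$ proper. Suppose that $\W'$ has an invertible ideal $\J$ with $\ol\J$ relatively ample, and that $R\Gamma(f^{-1}V,\W'_K)=\W_K(V)$ for all $V$ in a basis of affine open sets.
\be
\item The functors $f^\ast$ and $f_\ast$ are mutually inverse equivalences between coherent $\W_K$-modules and coherent $\W'_K$-modules. On the latter, $R^if_\ast=0$ for $i>0$.
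\item If $Y$ is quasi-compact, then every coherent $\W'_K$-module $M$ has a lattice $\M$ such that $f_\ast\M$ is a lattice in $f_\ast M$ with reduction $Rf_\ast\ol\M$.
\ee
\end{prop}
\begin{proof}
We may assume that $Y$ is quasi-compact. Let $\M$ be a lattice in $M$. By Serre's theorems, after replacing $\M$ by $\J^l\M$ with $l$ large, $\ol\M$ is relatively globally generated and has no higher direct images. Then for affine $V$, the complete module $\M(f^{-1}V)$ has reduction $\ol\M(f^{-1}V)$. It is therefore finitely generated over $\W(V)$, and it generates $\M$ on $f^{-1}V$. Its formation commutes with shrinking $V$, because this is true modulo $\pi$. This proves (b).

For (a), we may assume that $Y$ belongs to the given basis. We have just seen that every coherent $\W'_K$-module $M$ is a quotient of a finite free one, with kernel $M'$ say. By hypothesis, $H^i(Y',M)$ embeds in $H^{i+1}(Y',M')$ for $i\geq1$. Descending induction on $i$ shows that all these groups vanish. Thus $\Gamma(Y',-)$ is exact, and $M$ has a finite presentation. The adjunction maps are isomorphisms for finite free modules, and hence for all coherent modules.
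\end{proof}

\subsection{Star products}\label{Star}
Let $B$ be a commutative $\pi$-torsion-free $\R$-algebra, graded by $\mathbb Z^s$ for some $s\geq0$, whose homogeneous components are $\pi$-adically complete. A \emph{star product of depth $N\geq1$} on $B$ is an associative product with unit $1$ of the form
\[f\star g=fg+\sum_{j\geq1}\pi^{Nj}B_j(f,g).\]
Here $B_j\colon B\times B\to B$ is $\R$-bilinear, respects the grading, and is a differential operator of order at most $j$ in each variable, in the sense of Grothendieck. For homogeneous $G\in B$, let $B\{G^{-1}\}$ be the componentwise completion of $B[G^{-1}]$.

\begin{lem}
The product $\star$ extends to a star product of depth $N$ on $B\{G^{-1}\}$. For each $i$, the ring $(B\{G^{-1}\}/\pi^i,\star)$ is the universal localisation of $(B/\pi^i,\star)$ at $G$.
\end{lem}
\begin{proof}
Polydifferential operators extend uniquely to localisations and to $\pi$-adic completions. So the $B_j$ extend. Modulo $\pi^i$, the associativity and unit laws are identities between polydifferential operators, so they persist.

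Since $\ad(G)^i=0$ on $(B/\pi^i,\star)$, the powers of $G$ form a denominator set. Also $G$ is a $\star$-unit in $B\{G^{-1}\}/\pi^i$, being a unit modulo $\pi$. The resulting map from the Ore localisation is a map of flat $\R/\pi^i$-modules which is bijective modulo $\pi$. Hence it is bijective.
\end{proof}

In particular, a star product on the coordinate ring of an affine formal scheme gives a deformation $(\O,\star)$ of its special fibre. Any $\R$-algebra homomorphism between two such star product algebras extends uniquely to these sheaves.

\section{Tate's and Kiehl's Theorems for quantised blow-ups}\label{Blow}
\subsection{Quantisations}\label{Quant}
Let $\fY$ be a formal scheme and let $\W$ be a deformation of $\fY_k$. A \emph{chart of depth $N$} is an affine open set $\fU$ with an isomorphism of deformations $\sigma\colon\W|_\fU\to(\O_\fU,\star)$, where $\star$ has depth $N$. Charts of depths $N$ and $N'$ are \emph{compatible} if they agree modulo $\pi^{\min(N,N')}$ on their overlap.

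\begin{defn}
A \emph{quantisation} of $\fY$ is a deformation $\W$ together with a family of pairwise compatible charts which covers $\fY$ and is closed under restriction. A coherent ideal $\I\subset\O_\fY$ is \emph{coarse} if $\fY$ is covered by charts on each of which $\pi^a\in\I$ for some $a$ with $2a<N$, where $N$ is the depth of the chart.
\end{defn}

Let $C=\{\I_1,\ldots,\I_s\}$ be a finite set of coarse ideals. Choosing the deepest of $s$ charts at each point, we see that $\fY$ is covered by charts which satisfy this condition for all the $\I_i$ at once. We call these charts \emph{adapted} to $C$.

\subsection{Rees algebras}\label{Rees}
Let $(\Spf\B,\sigma)$ be an adapted chart of depth $N$. Thus the corresponding ideals $I_1,\ldots,I_s$ of $\B$ contain $\pi^a$, where $2a<N$. Form the Rees algebra
\[S=\bigoplus_{\mathbf n\in\mathbb N^s}I^{\mathbf n}t^{\mathbf n}\subset\B[t_1,\ldots,t_s],\qquad I^{\mathbf n}=I_1^{n_1}\cdots I_s^{n_s}.\]
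Extend $\star$ to $\B[t_1,\ldots,t_s]$ so that the $t_i$ are central. Each $\sigma^{-1}(I_i)$ is a two-sided ideal of $\W(\Spf\B)$, because it contains $\pi^N$. Let $\widetilde S$ be the Rees algebra of these ideals.

\begin{lem}
\be
\item The product $\star$ restricts to a star product of depth $N-2a$ on $S$, and $\sigma$ induces an isomorphism $\widetilde S\cong(S,\star)$.
\item A second adapted chart $\sigma'$ on $\Spf\B$, with constants $N'$ and $a'$, gives the same ring $\widetilde S$. The two maps $\widetilde S\to S$ agree modulo $\pi^e$, where $e=\min(N-2a,N'-2a')$.
\ee
\end{lem}
\begin{proof}
(a) If $D$ is a differential operator of order at most $j$ on $\B$, then
\[D(x_1\cdots x_l)=\sum_{J\subset\{1,\ldots,l\},\ |J|\leq j}\Big(\prod_{i\notin J}x_i\Big)D_J(1),\]
where $D_J$ is the iterated commutator of $D$ with the $x_i$ for $i\in J$. At most $j$ factors are missing from each term, and $\pi^a$ lies in every $I_i$. Hence $\pi^{aj}D(I^{\mathbf n})\subset I^{\mathbf n}$. Applying the formula in each variable gives
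\[\pi^{2aj}B_j(I^{\mathbf n},I^{\mathbf n'})\subset I^{\mathbf n+\mathbf n'}.\]
So the $\pi^{2aj}B_j$ are operators on $S$ of order at most $j$ in each variable, which is the first assertion. The ring $(S,\star)$ is generated by $\B$ and the $I_it_i$, because this is true modulo $\pi$, and each homogeneous component is complete with finitely generated reduction. Therefore it equals $\sigma(\widetilde S)$.

(b) Suppose that $N\leq N'$. Then $\sigma-\sigma'$ takes values in $\pi^N\B$, which lies in $\pi^eI_i$ for every $i$. So $\sigma^{-1}(I_i)=\sigma'^{-1}(I_i)$, and the two ring homomorphisms $\widetilde S\to S/\pi^eS$ agree on generators.
\end{proof}

\subsection{Theorem}\label{BlowUp}
Let $\fY_C$ be the admissible blow-up of $\fY$ along $\I_1\cdots\I_s$. Then $\fY_C$ carries a canonical quantisation $\W_C$. If $C\subset C'$, then $f\colon\fY_{C'}\to\fY_C$ underlies a morphism of deformations which satisfies the hypotheses of Proposition \ref{Criterion}. In particular, over any open subset of $\fY_C$, the functor $f^\ast$ is an equivalence from coherent $\W_{C,K}$-modules to coherent $\W_{C',K}$-modules.

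\begin{proof}
Over an adapted chart, $\fY_C$ has a basis of affine open sets with coordinate rings $S\{G^{-1}\}_0$, where $G$ is homogeneous of degree $(l,\ldots,l)$ for some $l\geq1$. By Lemmas \ref{Star} and \ref{Rees}(a), these rings carry compatible star products, and modulo each $\pi^i$ they are the degree zero parts of universal localisations of $\widetilde S$. By Lemma \ref{Rees}(b), the resulting deformations glue and their charts are compatible. This defines $\W_C$.

The inclusion of Rees algebras for $C\subset C'$ induces the morphism of deformations. Over a chart adapted to $C'$, it is the usual morphism of structure sheaves. Hence $R\Gamma(f^{-1}V,\W_{C',K})=\W_{C,K}(V)$ for every affine $V$ lying over such a chart, by Tate's Acyclicity Theorem.

It remains to find $\J$. A line bundle which is ample relative to $\fY$ is ample relative to $\fY_C$, so we may rename $C'$ as $C$ and work over $\fY$. Let $g\in I:=I_1\cdots I_s$, put $\tau=t_1\cdots t_s$ and $G=g\tau$, and consider the ring $L=(S\{G^{-1}\},\star)$. The element $\tau$ is central in $L_K$. Since $G$ is a unit in $L$, both $g$ and $\tau$ are units in $L_K$, and conjugation by $g$ equals conjugation by $G$. This automorphism preserves $L_0$, and it is trivial modulo $\pi$ because $\ol L$ is commutative.

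For $h\in I$, the element $h\star g^{-1}=(h\tau)\star G^{-1}$ lies in $L_0$ and reduces to $h/g$. So the left ideal $\J$ of $\W_C$ generated by $\sigma^{-1}(I)$ is invertible, with local generators $g$, and $\ol\J$ is the usual relatively ample bundle $\O(1)$ on the blow-up. It is independent of the chart by Lemma \ref{Rees}(b).
\end{proof}

\subsection{The quantisable topology}\label{Topology}
We call a subset of the generic fibre of $\fY$ \emph{quantisable} if it is the generic fibre $V$ of a quasi-compact open subset $\fV$ of some $\fY_C$. We call it \emph{basic} if $\fV$ can be taken to be a chart. The $\fY_C$ form a directed system, so these sets, with their finite coverings, form a $G$-topology. Specialisation is surjective on closed points, so every covering comes from a Zariski covering on some $\fY_C$. A sheaf for this topology is thus a family of sheaves on the $\fY_C$ which is compatible with direct images. By Theorem \ref{BlowUp}, the formula
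\[\sW(V):=\W_{C,K}(\fV)\]
defines a sheaf of $K$-algebras.

\begin{thm}
Coherent $\sW$-modules are equivalent to coherent $\W_K$-modules, and parts (a) and (b) of Theorem \ref{MainSheaf} hold for $\sW$.
\end{thm}
\begin{proof}
Let $\fV$ be any open subset of some $\fY_C$, and let $M$ be a coherent $\W_{C,K}$-module on $\fV$. By Theorem \ref{BlowUp}, the pullbacks of $M$ to the $\fY_{C'}$ with $C'\supset C$ define a coherent $\sW$-module $M^\sharp$, and $M\mapsto M^\sharp$ is exact and fully faithful.

To see that this functor is essentially surjective we may assume that $\fV$ is quasi-compact. A coherent $\sW$-module is the cokernel of a matrix on each member of a covering, and this covering is defined on a single $\fY_{C'}$. By exactness, the module has the form $M_i^\sharp$ on each member. The $M_i$ glue by full faithfulness, and the result descends to $\fV$ by Theorem \ref{BlowUp}.

Taking $\fV=\fY$ gives the first assertion. Now take $\fV$ to be a chart. Then Lemma \ref{Deform} and the vanishing of $R^if_\ast$ give everything else, apart from flatness. If $V'\subset V$ are basic, then $N\mapsto\widetilde N^\sharp(V')$ is an exact functor on finitely generated $\sW(V)$-modules which sends $\sW(V)$ to $\sW(V')$. It is therefore isomorphic to $\sW(V')\otimes_{\sW(V)}-$. The same arguments apply to right modules.
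\end{proof}

\section{Microlocalisation of co-admissible modules}\label{Micro}
Let $X$ and $\sL$ be as in \S\ref{MainResults}. By the flattening theorem \cite[II, Theorem 4.1]{BL}, $\sL$ extends to a locally free sheaf $\L$ on some formal model $\fX$. After multiplying $\L$ by a power of $\pi$, it is a \emph{Lie lattice}: it is closed under the bracket and its action preserves $\O_\fX$ \cite[Lemma 6.1]{AW}. We call an affine open subset of $\fX$ \emph{small} if $\L$ is free on it.

\subsection{The symbol calculus}\label{Symbol}
Let $\fU=\Spf\A$ be small, put $A=\A_K$, and let $\partial_1,\ldots,\partial_r$ be a basis of $\L(\fU)$. Write $U$ for the enveloping algebra of the Lie--Rinehart algebra $\L(\fU)_K$. By \cite[Theorem 3.1]{Rin}, there is a left $A$-linear bijection
\[\sigma\colon U\to A[\xi_1,\ldots,\xi_r],\qquad\partial_1^{\alpha_1}\cdots\partial_r^{\alpha_r}\mapsto\xi^\alpha,\]
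which carries $U(\pi^m\L(\fU))$ onto $\A[\pi^m\xi]$ for every $m\geq0$. Transport the product along $\sigma$ and write $f\star g=\sum_{j\geq0}B_j(f,g)$, where $B_j$ lowers the total degree in $\xi$ by $j$. Then $B_0(f,g)=fg$.

\begin{lem}
Each $B_j$ has order at most $j$ in each variable, and $\pi^{-mj}B_j$ preserves $\A[\pi^m\xi]$.
\end{lem}
\begin{proof}
The second assertion holds for $m=0$, and follows in general by homogeneity.

Put $e(u)=\exp(u_1\partial_1)\cdots\exp(u_r\partial_r)\in U[[u]]$, so that $\sigma(e(u))=e^{u\cdot\xi}$. The tensor product over $A$ of two left $U$-modules is a left $U$-module by the Leibniz rule, and $e(u)$ acts on it diagonally. Let $\Delta(x)=x\cdot(1\otimes1)\in U\otimes_AU$. Since $\Delta e(u)=e(u)\otimes e(u)$, the map $\Delta$ corresponds under $\sigma$ to $f(\xi)\mapsto f(\xi'+\xi'')$. Also $\Delta(e(u)e(v))=e(u)e(v)\otimes e(u)e(v)$. Hence $\log\sigma(e(u)e(v))$ is additive in $\xi$, and therefore linear. That is,
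\[\sigma(e(u)e(v))=\exp\big((u+v+F(u,v))\cdot\xi\big)\]
for some $F\in A[[u,v]]^r$ with $F(u,0)=F(0,v)=0$. For $b\in A$ we have $e(u)b=\phi_u(b)e(u)$, where $\phi_u(b)=\sum u^\alpha\partial^\alpha(b)/\alpha!$. Thus
\[(ae^{u\cdot\xi})\star(be^{v\cdot\xi})=\exp(F(u,v)\cdot\xi)\;ae^{u\cdot\xi}\;\phi_u(b)e^{v\cdot\xi}.\]

On the right, multiplication by $u_i$ or by $v_i$ is the operator $\partial/\partial\xi_i$ applied to the first or to the second argument. Consider a term formed from the degree $l$ part of $\phi_u$ and from monomials of $F\cdot\xi$ of bidegrees $(b_i,c_i)$ in $(u,v)$. It lowers the degree in $\xi$ by $j=l+\sum(b_i+c_i-1)$. Its orders in the two arguments are at most $l+\sum b_i$ and $l+\sum c_i$. Both are at most $j$, because $b_i,c_i\geq1$.
\end{proof}

\subsection{The tubes}\label{Tubes}
Let $q\colon\fY_m\to\fX$ be the $\pi$-adic completion of $\Spec\Sym(\pi^m\L)$. Its generic fibre is the tube $Y_m$. Let $D_m(\fU)$ be the $\pi$-adic completion of $U(\pi^m\L(\fU))$. For $m\geq1$, Lemma \ref{Symbol} identifies $D_m(\fU)$ with $\O_{\fY_m}(q^{-1}\fU)$ equipped with a star product of depth $m$. Modulo $\pi^m$ this identification is the ring isomorphism which is the identity on $\A$ and $\pi^m\L(\fU)$, whatever the basis. By \S\ref{Star}, we obtain a quantisation $\W_m$ of $\fY_m$ with $\W_m(q^{-1}\fU)=D_m(\fU)$. The maps $D_{m+1}(\fU)\to D_m(\fU)$ give morphisms $\iota_m\colon(\fY_m,\W_m)\to(\fY_{m+1},\W_{m+1})$.

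\begin{lem}
Co-admissible $\w{\sU(\sL)}$-modules $\sM$ on $X$ are equivalent to families $(M_m)_{m\geq2}$ of coherent $\W_{m,K}$-modules with isomorphisms $\iota_m^\ast M_{m+1}\cong M_m$. If $U$ is the generic fibre of $\fU\subset\fX$, then $\sM(U)=\varprojlim M_m(q^{-1}\fU)$.
\end{lem}
\begin{proof}
For small $\fU$, the presentation $\w{\sU(\sL)}(U)=\varprojlim D_m(\fU)_K$ is a Fr\'echet--Stein structure \cite[Theorem 6.4]{AW}. Co-admissible sheaves on $U$ are equivalent to co-admissible modules over this algebra \cite[Theorem 9.5]{AW}. So over $\fU$ the statement follows from Lemma \ref{Deform} and \cite[Corollary 3.3]{ST}. These equivalences commute with shrinking $\fU$, by the construction of $\w\otimes$ in \cite[\S7.3]{AW}, and objects on both sides can be glued.
\end{proof}

\subsection{A quantised formal model of $T$}\label{Model}
Let $\fY_m^\times\subset\fY_m$ be the complement of the zero section of the special fibre. The ideal of this zero section contains $\pi$, so it is coarse when $m\geq3$. Let $\fY'_m\to\fY_m$ be its quantised blow-up, which has charts of depth $m-2$. It has an open covering
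\[\fY'_m=\fY_{m-1}\cup\fA_m,\]
where the ideal is generated by $\pi$ on the first set and by $\pi^m\L$ on the second. The generic fibre of $\fA_m$ is the shell $|\pi|^{1-m}\leq\|\xi\|\leq|\pi|^{-m}$. It contains $\fY_{m-1}^\times=\fY_{m-1}\cap\fA_m$ and $\fY_m^\times$ as disjoint open subsets.

The deformation induced on $\fY_{m-1}$ is $\W_{m-1}$. Indeed, over a small $\fU$ both rings of sections are the same completion of the enveloping algebra, with the same map $\sigma$. We may therefore glue along the $\fY_m^\times$ to obtain a formal model
\[\fT=\fY_2\cup\fA_3\cup\fA_4\cup\cdots\]
of $T$ with a deformation $\W$. Each basis of $\L(\fU)$ gives a single map $\sigma$ on the whole preimage of $\fU$. Its restrictions are charts of depth $2$ on $\fY_2$, of depth $m-2$ on $\fA_m$, and of depth $m$ on $\fY_m^\times$. On each piece the maps for different bases agree to the stated depth, so these charts make $\W$ a quantisation. We define the quantisable subsets of $T$ and the sheaf $\sW$ by applying \S\ref{Topology} to $(\fT,\W)$.

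\begin{proof}[Proof of Theorem \ref{MainSheaf}]
Parts (a) and (b) are in Theorem \ref{Topology}. The tube $Y_m$ is the generic fibre of the open set $\fT_m=\fY_2\cup\fA_3\cup\cdots\cup\fA_m$.

Let $V$ be as in (c). After a dilation, $V$ lies in the generic fibre of $\fV=\fA_3\cup\cdots\cup\fA_l$ for some $l$. By \cite[I, Lemma 4.4]{BL}, it comes from an open subset of the blow-up of $\fV$ along an ideal containing some $\pi^a$. Dilation by $\pi^{-m}$ identifies $\fV$ with $\fA_{m+3}\cup\cdots\cup\fA_{m+l}$. Transport the ideal, and extend it to $\fT$ by taking the schematic closure of the subscheme it defines. The extension contains $\pi^a$, and it is the unit ideal on $\fT_{m+1}$. All the other shells have depth at least $m$. So the extension is coarse once $m>2a$.
\end{proof}

For example, let $X$ be the closed unit disc with its standard model and lattice. Blowing up $(\pi^a,x,\pi^m\xi-1)$ on $\fY_m^\times$ shows that the polydisc $|x|\leq|\pi|^a$, $|\xi-\pi^{-m}|\leq|\pi|^{a-m}$ is quantisable whenever $0<2a<m$. These are the scales described in \S\ref{Uncertainty}.

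\begin{proof}[Proof of Theorem \ref{MainEquiv}]
For $3\leq l\leq m$ there is a morphism
\[\fY_{l-1}\cup\fA_l\cup\cdots\cup\fA_m\longrightarrow\fY_l\cup\fA_{l+1}\cup\cdots\cup\fA_m\]
which is $\fY'_l\to\fY_l$ over $\fY_l$ and the identity over the shells. Let $f_m\colon\fT_m\to\fY_m$ be the composite of these. By Theorem \ref{BlowUp}, $f_m^\ast$ is an equivalence on coherent modules after inverting $\pi$, with inverse $f_{m\ast}$. By construction, $f_{m+1}$ restricts to $\iota_mf_m$ on $\fT_m$. So restriction from $\fT_{m+1}$ to $\fT_m$ corresponds to $\iota_m^\ast$. As $\fT$ is the union of the $\fT_m$, coherent $\W_K$-modules are equivalent to the families in Lemma \ref{Tubes}. Now apply that Lemma and Theorem \ref{Topology}.
\end{proof}

We also write $\mu(\sM)$ for the coherent $\W_K$-module on $\fT$ corresponding to $\sM$. Its restriction to $\fT_m$ is $f_m^\ast M_m$.

\section{Characteristic cycles}\label{Cycles}
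From now on $X$ is smooth of pure dimension $n$, and $\sL=\T$. We identify the special fibre of each $\fY_m$ with the total space $q\colon E\to\fX_k$ of the vector bundle $\ol\L^\vee$, and write $0$ for its zero section.

\subsection{Definition}
Let $\sM$ be co-admissible and let $\M_m$ be a lattice in $M_m$. The \emph{characteristic variety of level $m$} is the support $\Ch_m(\sM)\subset E$ of $\ol{\M_m}$. If it has dimension at most $n$, then the \emph{characteristic cycle} $\CC_m(\sM)$ is the $n$-dimensional cycle of $\ol{\M_m}$. In any case we put
\[\kappa_m(\sM)=\sum_i(-1)^i[L_i0^\ast\ol{\M_m}]\in G_0(\fX_k).\]
None of these depends on the lattice, by \S\ref{Brauer}. By Theorem \ref{BlowUp}, $\Ch_m(\sM)$ is the image under $f_m$ of the support of $\mu(\sM)$ in $\fT_m$.

\subsection{Dimension}\label{Dimension}
Recall that the \emph{grade} $j(M)$ of a module over a ring $D$ is the least $i$ with $\Ext^i_D(M,D)\neq0$. The special fibre of $\fX$ may be very singular. We compensate for this by working modulo $\pi^m$, where $D_m(\fU)$ is still commutative.

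\begin{prop}
Let $\fU=\Spf\A$ be small. There is $m_0$ such that for every $m\geq m_0$ and every non-zero, finitely generated, $\pi$-torsion-free $D_m(\fU)$-module $N$, we have $j(N_K)=2n-\dim\ol N$.
\end{prop}
\begin{proof}
Let $\B=\A\langle\xi_1,\ldots,\xi_n\rangle$ and $D=D_m(\fU)$, so that $D/\pi^m\cong\B/\pi^m$. Write $\B$ as a quotient of $P=\R\langle z_1,\ldots,z_s\rangle$, and let $\omega=\RHom_P(\B,P)[s-2n]$. Since $\B_K$ is smooth with trivial canonical bundle, $\omega_K\cong\B_K$. So there are morphisms $\B\to\omega\to\B$ in the derived category whose composites in both orders are $\pi^c$, for some $c$ independent of $m$. We take $m>3c$.

Let $F=N/\pi^mN$ and $d=\dim\ol N$, and put $j=2n-d$. Consider
\[E^i=\Ext_D^i(N,D),\quad G^i=\Ext^i_{\B/\pi^m}(F,\B/\pi^m),\quad H^i=\Ext_P^{i+1+s-2n}(F,P).\]
We have $G^i=\Ext^{i+1}_\B(F,\B)$ and $H^i=\Ext^{i+1}_\B(F,\omega)$. So there are maps both ways between $G^i$ and $H^i$ with composites $\pi^c$. There are also exact sequences
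\begin{equation}\label{UCT}
0\to E^i/\pi^mE^i\to G^i\to E^{i+1}[\pi^m]\to0.
\end{equation}
If $H^i=0$, then $\pi^cE^i\subset\pi^mE^i$, so $\pi^cE^i=0$ by Nakayama's Lemma. The ring $P$ is regular and $F$ has codimension $s+1-d$ over it, so $H^i=0$ for $i<j$. Therefore $j(N_K)\geq j$.

Let $\fp$ be the generic point of a $d$-dimensional component of the support of $F$. By local duality, $H^i_\fp=0$ for $i\neq j$, and $H^j_\fp$ is the Matlis dual of $F_\fp$. Choose an affine neighbourhood $V$ of $\fp$ on which $H^i$ vanishes for $i\neq j$, and apply the exact functor $-\otimes_D\W_m(V)$ to the modules in (\ref{UCT}). Then $\pi^c$ kills $G^{j-1}$ and, as before, $E^{j+1}$.

Suppose that $E^j_K=0$. By (\ref{UCT}), $\pi^c$ kills $E^j[\pi^m]$, and since $m>c$ it kills the whole torsion module $E^j$. Then $\pi^{2c}$ kills $G^j$, so $\pi^{3c}$ kills $H^j_\fp$ and hence $F_\fp$. This is absurd, because $\pi^{m-1}F_\fp\cong\ol N_\fp\neq0$.
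\end{proof}

\begin{proof}[Proof of Theorem \ref{MainIndex}(a)]
By \cite[\S5]{ABW}, $d(\sM)$ is the maximum of $2n-j(\sM(U))$, as $U$ runs over the generic fibres of a finite covering of $\fX$ by small sets. By \cite[Lemma 8.4]{ST}, the grades of the modules $M_m(q^{-1}\fU)$ are at least $j(\sM(U))$, with equality for large $m$. Now apply the Proposition.
\end{proof}

\subsection{Theorem}\label{Level}
The class $\kappa(\sM):=\kappa_m(\sM)$ is independent of $m\geq2$.

\begin{proof}
Consider the blow-up $f\colon\fY'_{m+1}=\fY_m\cup\fA_{m+1}\to\fY_{m+1}$, with its invertible ideal $\J$. By Proposition \ref{Criterion}(b), there is a lattice $\N$ in $f^\ast M_{m+1}$ such that $Rf_\ast\ol\N$ is the reduction of a lattice in $M_{m+1}$. The restriction of $\N$ to $\fY_m$ is a lattice in $M_m$.

We work on the special fibre of $\fY'_{m+1}$. Let $h$ be its projection to $\fX_k$, and let $Z$ be the preimage under $f$ of the zero section. Then $Z$ is proper over $\fX_k$, so there is a map $h_\ast\colon G_0(Z)\to G_0(\fX_k)$. Let $\Lambda$ be the pullback of $\pi^{m+1}\L$ to this special fibre. The tautological map $\Lambda\to\O$ factors as
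\[\Lambda\longrightarrow\O(1)\stackrel{\epsilon}{\longrightarrow}\O,\]
where $\epsilon$ is the reduction of the inclusion of $\J$. Let $\cK$ and $\cK'$ be the Koszul complexes of $\Lambda\to\O$ and of $\Lambda(-1)\to\O$. Both are exact outside $Z$.

By the projection formula, $h_\ast[\cK\otimes\ol\N]=\kappa_{m+1}(\sM)$. The complex $\cK'$ is exact on $\fA_{m+1}$, and on $\fY_m$ it is the Koszul resolution of the zero section. So $h_\ast[\cK'\otimes\ol\N]=\kappa_m(\sM)$.

Now $\epsilon$ induces a map $\cK\otimes\ol\N\to\cK'\otimes\ol\N$. Its cone has a finite filtration whose graded pieces are shifts of the complexes
\[\textstyle\bigwedge^i\Lambda\otimes\big(\ol\N\stackrel{\epsilon^i}{\longrightarrow}\ol\N(-i)\big).\]
The map $\epsilon^i$ is the reduction of the inclusion of lattices $\N\subset\J^{-i}\N$, whose quotient $\Q$ is supported on $Z$. Its kernel and cokernel are thus $\Q[\pi]$ and $\ol\Q$. These have the same class in $G_0(Z)$ by Lemma \ref{Brauer}, so the cone has class zero.
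\end{proof}

\subsection{Lemma}\label{Leading}
Suppose that $\fX_k$ is proper. Let $F$ be a coherent sheaf on $E$ of dimension at most $d$, where $d\geq n$, and let $z$ be its $d$-dimensional cycle. For line bundles $H$ and $H'$ on $\fX_k$, the polynomial $t\mapsto\chi(\fX_k,L0^\ast F\otimes H'\otimes H^t)$ has degree at most $d-n$. Its coefficient of $t^{d-n}$ is $\deg(H^{d-n}\cdot0^!z)/(d-n)!$.

\begin{proof}
Filter $G_0$ by dimension of support. Rationally equivalent $i$-cycles have the same class in $\gr_iG_0$ \cite[Example 15.1.5]{Ful}. The map $q^\ast\colon A_{i-n}(\fX_k)\to A_i(E)$ on Chow groups is bijective, with inverse $0^!$ \cite[Theorem 3.3]{Ful}. By induction on $d$, it follows that $[F]=q^\ast\beta$, where $\beta$ is the class of the cycle $0^!z$ plus classes of smaller dimension. Since $L0^\ast q^\ast\beta=\beta$, the result is the usual formula for the leading term of a Hilbert polynomial.
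\end{proof}

\subsection{The index formula}
We write $\DR(\sM)=\Omega_X^\bullet\otimes\sM$ for the de Rham complex, placed in degrees $0,\ldots,n$. Its hypercohomology is the de Rham cohomology of $\sM$.

\begin{lem}
Let $C$ be a bounded complex of complete $\pi$-torsion-free $\R$-modules such that $\ol C$ has finite dimensional cohomology. Then $C$ is quasi-isomorphic to a complex of free $\R$-modules of ranks $\dim H^i(\ol C)$.
\end{lem}
\begin{proof}
Choose a complement to the cocycles in $\ol C^i$, lift a basis of it, and let $P^i\subset C^i$ be the closed span of the lifts. The modules $P^i\oplus dP^{i-1}$ form an acyclic subcomplex, and the quotient is as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainIndex}(b)]
Let $\fU$ be small, with generic fibre $U$, and abbreviate $D_m(\fU)$ and $M_m(q^{-1}\fU)$ to $D_m$ and $M_m$. For a $D_m$-module $N$, let
\[\textstyle\DR_m(N)=\Hom_\A(\bigwedge^\bullet\pi^m\L(\fU),N)\]
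with the de Rham differential. The bracket and the anchor of $\pi^m\L$ vanish modulo $\pi$. So the reduction of $\DR_m(N)$ is the tensor product of $\ol N$ with the dual of the Koszul resolution of the zero section.

In particular, the inclusion of $\det(\pi^m\L(\fU))^\vee[-n]$ in $\DR_m(D_m)$ is a quasi-isomorphism modulo $\pi$. By the Lemma it is a quasi-isomorphism. Hence the map $\DR(D_{m+1,K})\to\DR(D_{m,K})$ is a quasi-isomorphism of bounded complexes of flat right $D_{m+1,K}$-modules. Tensoring with $M_{m+1}$ shows that $\DR(M_{m+1})\to\DR(M_m)$ is a quasi-isomorphism. Since $\varprojlim^1M_m=0$ \cite[\S3, Theorem B]{ST}, so is $\DR(\sM(U))\to\DR(M_m)$.

Cover $\fX$ by finitely many small sets. The sheaf $\sM$ is acyclic on the generic fibres of their intersections \cite[Proposition 9.5]{AW}. So the de Rham cohomology of $\sM$ is computed by $C_K$, where $C$ is the total \v{C}ech complex of $\DR_m(\M_m)$. By the self-duality of the Koszul complex, $\ol C$ computes
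\[R\Gamma\big(\fX_k,\,L0^\ast\ol{\M_m}\otimes\det\ol\L^\vee\big)[-n].\]
This is finite dimensional, because $\fX_k$ is proper when $X$ is. The Lemma now shows that the de Rham cohomology is finite dimensional, and that
\[\chi(\sM)=(-1)^n\chi\big(\fX_k,\kappa(\sM)\otimes\det\ol\L^\vee\big).\]
When $\sM$ is weakly holonomic, apply part (a) and Lemma \ref{Leading} with $d=n$.
\end{proof}

\section{Ample cotangent bundles}\label{Ample}
\subsection{Positivity}\label{Positivity}
We use the following theorem of Fulton and Lazarsfeld, which holds in any characteristic \cite[Theorem II]{FL}, \cite[Theorem 12.1]{Ful}. In an ample vector bundle of rank $n$ over a projective variety, every $n$-dimensional cone has strictly positive intersection number with the zero section.

\begin{lem}
Suppose that $\fX_k$ is projective, $E$ is ample and $H$ is a very ample line bundle. If $z$ is a non-zero effective $d$-cycle on $E$ with $d\geq n$, then $\deg(H^{d-n}\cdot0^!z)>0$.
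\end{lem}
\begin{proof}
We may assume that $k$ is algebraically closed and that $z$ is a subvariety $Z$. The closure of $\{(t\xi,t):\xi\in Z,\ t\neq0\}$ in $E\times\mathbb A^1$ has fibre $Z$ at $t=1$. Its fibre at $t=0$ is non-empty and stable under scaling. So $z$ is rationally equivalent to a non-zero effective sum of cones, and we may assume that $Z$ is a cone.

If $d=n$, we apply the theorem just quoted. If $d>n$, then $q(Z)$ is a closed subvariety of positive dimension. A divisor in $|H|$ which does not contain $q(Z)$ must meet it, and so cuts out on $Z$ a non-zero effective cycle of dimension $d-1$. We conclude by induction.
\end{proof}

\subsection{Theorem}\label{Faithful}
Suppose that $X$ is proper and that $\ol\L^\vee$ is ample. If $\sM$ is a non-zero co-admissible $\w\D$-module, then $M_2\neq0$. If $\sM$ is also weakly holonomic, then $(-1)^n\chi(\sM)>0$.

\begin{proof}
The scheme $\fX_k$ is projective, because $\det\ol\L^\vee$ is ample. By Bernstein's inequality \cite[Theorem A(ii)]{ABW}, $d:=d(\sM)\geq n$. By Theorem \ref{MainIndex}(a), $\ol{\M_m}$ has dimension exactly $d$ for large $m$. So $\kappa_m(\sM)\neq0$, by Lemmas \ref{Leading} and \ref{Positivity}. Then $\kappa_2(\sM)\neq0$ by Theorem \ref{Level}, and hence $M_2\neq0$. The last assertion follows from Theorem \ref{MainIndex}(b) and Lemma \ref{Positivity}.
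\end{proof}

\begin{proof}[Proof of Theorem \ref{MainFinite}]
Extension of scalars to a finite extension of $K$ is exact and faithful, and it preserves co-admissibility, $d$ and $\chi$. So we may assume that the ample model is defined over $K$. Let $\L$ be its dual, multiplied by a power of $\pi$ so that it is a Lie lattice.

The functor $\sM\mapsto M_2$ is exact, since it is the restriction of $\mu$ to $\fY_2$. By the Theorem, it preserves strict inclusions. Coherent $\W_{2,K}$-modules are Noetherian by Lemma \ref{Deform}, which proves (a).

Subquotients of weakly holonomic modules are weakly holonomic, by Theorem \ref{MainIndex}(a). The integer $(-1)^n\chi$ is additive on short exact sequences, and it is positive on each non-zero weakly holonomic module. This proves (b).
\end{proof}

\section{Curves}\label{Curves}
In this section $X$ is a smooth, projective, geometrically connected curve, $\sM$ is weakly holonomic, and $m$ is large enough for Theorem \ref{MainIndex} to apply.

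\subsection{Horizontal and vertical multiplicities}\label{Mult}
For a closed point $x\in\fX_k$, let $e_m(x)$ be the multiplicity of the fibre $E_x$ in $\CC_m(\sM)$. Any other integral curve $Z\subset E$ dominates a component of $\fX_k$. We call it \emph{horizontal}, and define $q_\ast[Z]$ to be that component multiplied by the degree of $Z$ over it. Fibres are sent to zero by $q_\ast$. Put $\rho_m=q_\ast\CC_m(\sM)$.

\begin{lem}
\be
\item $-\chi(\sM)\geq\deg(\ol\L^\vee\cdot\rho_m)+\sum_xe_m(x)[k(x):k]$.
\item If $e_m(x)>0$ and $\pi\in\fm_x^\nu\subset\O_{\fX,x}$, then $\nu\leq e_m(x)$.
\ee
\end{lem}
\begin{proof}
(a) We use Theorem \ref{MainIndex}(b). A fibre $E_x$ contributes $[k(x):k]$. A curve $Z$ in the zero section contributes $\deg(\ol\L^\vee\cdot q_\ast[Z])$. Any other horizontal curve $Z$ defines a non-zero rational section of $\ol\L^\vee$ on the normal completion of $Z$. It contributes the degree of the divisor of zeros of this section, which is at least $\deg(\ol\L^\vee\cdot q_\ast[Z])$.

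(b) Let $F$ be the stalk of $\M_m/\pi^2\M_m$ at the generic point of $E_x$. Then $F/\pi F$ has length $e_m(x)$, and $\fm_x^\nu F\supset\pi F\neq0$. By Nakayama's Lemma, the chain $F\supset\fm_xF\supset\cdots\supset\fm_x^\nu F$ is strictly decreasing.
\end{proof}

\subsection{Bounded multiplicities}\label{Bounded}
We say that $\sM$ is \emph{lisse over} an open set $\fU\subset\fX$ if it is a coherent $\O$-module on the generic fibre $U$. It is then a vector bundle with connection there.

Suppose that $\fU=\Spf\A$ is small and that $\sM(U)$ is finitely generated over $\O(U)$. An $\A$-lattice in $\sM(U)$ is stable under $\pi^m\L(\fU)$ for large $m$, so $\sM(U)$ is a Banach $D_m(\fU)_K$-module. The map $\sM(U)\to M_m(q^{-1}\fU)$ then has a continuous retraction and dense image, so it is bijective. Two things follow. First, $\rho_m$ is eventually constant over $\fU$. Second, $\sM$ is lisse over $\fU$, since at each large level localisation to an affinoid subdomain $U'$ is given by $\O(U')\widehat\otimes_{\O(U)}-$, by \cite[Proposition 2.3]{AW}.

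\begin{prop}
Suppose that the cycles $\rho_m$ are bounded over an open set $\fU\subset\fX$. Then the function $e_m$ on $\fU$ is independent of $m$ for large $m$, and $\sM$ is lisse over the complement of its support in $\fU$.
\end{prop}
\begin{proof}
We work over $\fU$, with $\N$ as in the proof of Theorem \ref{Level}. The sheaf $\ol\N$ has dimension at most one on $\fY_m$ and on $\fY_{m+1}^\times$, and the complement of these two open sets is a curve. So $\dim\ol\N\leq1$, and $\CC_{m+1}(\sM)$ is the direct image under $f$ of the cycle of $\ol\N$. It follows that $\rho_{m+1}-\rho_m$ is the contribution of the horizontal components of $\ol\N$ which do not meet $\fY_m$.

Hence $\rho_m$ is non-decreasing. Being bounded, it is eventually constant, so for large $m$ there are no such components. In particular no horizontal component meets $\fY_{m+1}^\times$, and by the same statement one level down, none meets $\fY_m^\times$. Thus for large $m$ the support of $\ol\N$ in $\fA_{m+1}$ lies over finitely many closed points of $\fU$.

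Fix such an $m$ and a closed point $x\in\fU$. Choose a small neighbourhood $\Spf\A$ of $x$ which contains none of these finitely many points, except possibly $x$. Let $\partial$ be a basis of $\L$ on it. Over this neighbourhood, $\fA_{m+1}=\Spf\A\langle u,v\rangle/(uv-\pi)$, and the coordinates lift to the commuting operators $u=\pi^{m+1}\partial$ and $v=\pi u^{-1}$. They act injectively on the module $N$ of sections of $\N$, and $\ol N$ is finitely generated over $k[u,v]/(uv)$.

The open sets $\fY_m^\times$ and $\fY_{m+1}^\times$ are obtained by inverting $v$ and $u$ respectively. Therefore
\[\operatorname{rank}_{k[v]}N/uN=e_m(x)[k(x):k],\qquad\operatorname{rank}_{k[u]}N/vN=e_{m+1}(x)[k(x):k].\]
The rank of a finitely generated $k[v]$-module is $\dim\operatorname{coker}v-\dim\ker v$. So both ranks equal the Euler characteristic of the Koszul complex of $(u,v)$ on $N$, and $e_m(x)=e_{m+1}(x)$.

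If this number is zero, then $\ol N$ is finite dimensional, and hence so is $N_K$. But an $\O$-coherent $\D$-module is locally free, so on a smooth affinoid curve there are no non-zero finite dimensional $\D$-modules. Thus $N=0$.

Now let $\fU'\subset\fU$ be small and disjoint from the support of $e_m$. We have shown that over $\fU'$, the sheaf $\mu(\sM)$ vanishes on all but finitely many shells. So $M_m(q^{-1}\fU')$ is independent of $m$ for large $m$, and equals $\sM(U')$. Moreover $\Ch_m(\sM)$ lies in the zero section over $\fU'$. Hence $\M_m(q^{-1}\fU')$ is finitely generated over $\O(\fU')$, because it is complete and this is true modulo $\pi$.
\end{proof}

\subsection{Proof of Theorem \ref{MainCurves}(a)}
Here a model of $X$ means the completion of a flat projective $\R$-model. Put $b=-\chi(\sM)$.

\emph{Step 1: on any model $\fX$, the module $\sM$ is lisse outside finitely many closed points.} After a finite extension of $K$, the model $\fX$ is dominated by a regular semistable model \cite{Liu2}. After a further unramified extension, each component of its special fibre has a smooth rational point. Coherence descends along finite field extensions, so we may assume that $\fX$ is such a model.

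Let $Z$ be a component of $\fX_k$, and lift a smooth rational point of $Z$ to $P\in X(K)$. Since $g\geq2$, there is an effective canonical divisor containing $P$. Its closure in $\fX$ defines a model of $\Omega^1_X$ with non-negative degree on every component and positive degree on $Z$. Let $\L$ be a Lie lattice proportional to the dual of this model. By Lemma \ref{Mult}(a), the multiplicity of $Z$ in $\rho_m$ is at most $b$. By Proposition \ref{Bounded}, $\sM$ is lisse over a dense open subset of $Z$.

\emph{Step 2: uniform bounds.} Let $\fX_0$ be the minimal regular model of $X$ over $\R$. Inductively, let $B_i\subset\fX_i$ be the finite set of points with no neighbourhood over which $\sM$ is lisse, and let $\fX_{i+1}$ be the blow-up of $\fX_i$ along $B_i$. Then $B_{i+1}$ maps onto $B_i$.

The canonical sheaf of $\fX_0$ has non-negative degree on every component \cite[Corollary 9.3.26]{Liu1}. On $\fX_i$ we use a Lie lattice proportional to the dual of its pullback. By Step 1 and \S\ref{Bounded}, the cycles $\rho_m$ on $\fX_i$ are bounded. So by Proposition \ref{Bounded}, $B_i$ lies in the support of $e_m$ for large $m$. Lemma \ref{Mult} now gives
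\[\sum_{x\in B_i}\ord_x(\pi)\,[k(x):k]\leq b\quad\text{for all }i,\]
where $\ord_x$ is the $\fm_x$-adic order. In particular, $B_{i+1}\to B_i$ is bijective for large $i$.

\emph{Step 3: the limit points are classical.} Let $x_i\in B_i$ be a compatible sequence. Both $\ord_{x_i}(\pi)$ and $[k(x_i):k]$ are non-decreasing, so they are eventually constant. Near $x_{i+1}$, the element $\pi$ is divisible by the $\ord_{x_i}(\pi)$-th power of an equation of the exceptional curve. After discarding finitely many terms, we may therefore assume that $k(x_i)=k(x_0)$ and $\ord_{x_i}(\pi)=\nu$ for all $i$, and that $\pi$ is a unit multiple of $t^\nu$ for some regular parameters $(t,y_0)$ at $x_0$.

Then $t$ has order one at every $x_i$, so it is an equation of the exceptional curve at each stage. As the residue fields do not grow, there are $c_i\in\O_{\fX_0,x_0}$ such that $t$ and $y_i=y_{i-1}/t-c_i$ are regular parameters at $x_i$. Put
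\[y=y_0-\sum_{i\geq1}c_it^i\in\widehat\O_{\fX_0,x_0}.\]
The quotient by $y$ is a discrete valuation ring which is finite and flat over $\R$. So $y$ has exactly one zero $P$ among the points of $X$ specialising to $x_0$. The points specialising to $x_i$ are those among them with $|y|<|\pi|^{i/\nu}$. The locus $|y|\leq|t|$ is affinoid, and $|y|$ is bounded away from zero on its intersection with any affinoid subdomain of $X\setminus\{P\}$. So for large $i$, no point of such a subdomain specialises to $x_i$.

Let $S$ be the finite set of points $P$ obtained in this way. Every affinoid subdomain of $X\setminus S$ lies in the generic fibre of $\fX_i\setminus B_i$ for large $i$. Hence $\sM$ is a vector bundle on the connected space $X\setminus S$, of rank $r$ say. On $\fX_i$ we then have $\rho_m=r[\fX_{i,k}]$ for large $m$, and $|S|\leq|B_i|$ for large $i$. Lemma \ref{Mult}(a) gives $(2g-2)r+|S|\leq b$. \qed

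\subsection{Proof of Theorem \ref{MainCurves}(b)}
Since $g\leq1$, there is a non-zero global vector field $\theta$ on $X$. Choose $(\fX,\L)$, and rescale $\theta$ so that it lies in $\L(\fX)$. For $j\geq0$ let
\[\sN_j=\w\D/\w\D(1-\pi^j\theta).\]
Let $U$ be a connected affinoid subdomain of $X$. The operator $1-\pi^j\theta$ has order one, so it is neither left invertible nor a zero divisor in the ring $\D(U)$ of finite order operators. Since $\w\D(U)$ is faithfully flat over $\D(U)$ on both sides \cite[Theorem B]{ABW}, the module $\sN_j(U)$ is non-zero and has no non-zero maps to $\w\D(U)$. So $\sN_j$ is non-zero and weakly holonomic.

If $j>m$, then $1-\pi^j\theta$ is a unit in $\W_m$, so $\sN_j$ vanishes at level $m$. Hence $\prod_j\sN_j$ is a finite direct sum at each level, and it is co-admissible and weakly holonomic. The submodules $\bigoplus_{j\leq l}\sN_j$ form a strictly ascending chain in it. \qed

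\end{document}
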